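# Shioda's unirationality conjecture fails for elliptic surfaces, for surfaces with $p_g=0$, and in every characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Shioda conjectured that a simply connected supersingular surface is unirational. The known counterexamples, due to Church, are of general type, have $p_g>0$, and were obtained only in certain large characteristics. We apply the mixed-characteristic smoothing method of Lee and Nakayama to a bielliptic surface glued to itself. This gives simply connected surfaces of general type with $p_g=q=0$ and no rational curves, over every algebraically closed field of characteristic $\ne2,3$ other than $\overline{\mathbb F}_p$. We also construct counterexamples of Kodaira dimension one, with $p_g=q=0$, over every algebraically closed field of positive characteristic.

## 1. Introduction

Let $X$ be a smooth projective surface over an algebraically closed field. We call $X$ *supersingular* if $\rho(X)=b_2(X)$, and *simply connected* if $\pi_1^{\text{ét}}(X)=1$. We write $q=h^1(\mathcal O_X)$. Rational curves may be singular.

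Shioda proved that unirational surfaces are supersingular [Sh74]. He conjectured the converse for simply connected surfaces in characteristic $p>0$ [Sh77].

### Previous results

- Church [Ch] gave the first counterexamples in 2025. They are product-quotient surfaces of general type with $p_g>0$. They exist over $\overline{\mathbb F}_p$ for an infinite set of primes beginning $1091, 2339, 6551$, and have finitely many rational curves of each degree.
- Church's obstruction uses symmetric differentials. Kloosterman [Kl, §1] notes that it is unclear whether this method can give a counterexample of Kodaira dimension one.
- In the positive direction, simply connected Enriques surfaces, which occur only for $p=2$, are unirational [Bl]. A recent preprint of Zou [Zo] proves that supersingular K3 surfaces of Artin invariant at most $9$ are unirational.

To my knowledge, the conjecture remained open for surfaces of Kodaira dimension one, for surfaces with $p_g=0$, and in each characteristic not reached by Church's examples. We disprove it in all three cases.

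### New results

**Theorem A.** *Let $k$ be an algebraically closed field that is not algebraic over a finite field.*

1. *If $\operatorname{char}k\neq2,3$, there is a simply connected smooth projective surface $X/k$ with $K_X$ ample, $K_X^2=2$, $p_g=q=0$ and $\rho=b_2=8$ that contains no rational curve.*
2. *In any characteristic, there is a simply connected minimal elliptic surface $X/k$ with $\kappa=1$, $p_g=q=0$ and $\rho=b_2=10$ that contains only finitely many rational curves.*

*In both cases $X$ belongs to a smooth projective family, over a connected base, whose complex members exist and are topologically simply connected. In positive characteristic, $X$ lifts to the Witt vectors of $k$.*

The next theorem includes the field $\overline{\mathbb F}_p$, over which the conjecture is stated in [Ch].

**Theorem B.** *Let $k$ be any algebraically closed field of characteristic $p>0$.*

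1. *There is a simply connected minimal elliptic surface over $k$ with $\kappa=1$, $p_g=q=0$ and $\rho=b_2=10$ that contains only finitely many rational curves.*
2. *There is a simply connected supersingular surface of general type over $k$ that contains only finitely many curves of geometric genus at most $1$.*

None of these surfaces is uniruled. Thus Shioda's conjecture fails for both $\kappa=1$ and $\kappa=2$ in every characteristic. We do not prove Theorem A(1) over $\overline{\mathbb F}_p$ or in characteristics $2$ and $3$, and we prove nothing about K3 surfaces.

### Method and credit

Theorem A uses the strategy of Lee–Nakayama [LN], which extends Lee–Park [LP] to positive characteristic. One constructs a singular surface over a discrete valuation ring of mixed characteristic and shows that it has no obstruction to smoothing. One then computes $\pi_1$ of a complex smoothing and applies Grothendieck's specialization theorem.

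In [LN] the singular surface is rational. Here it is non-normal, and its normalization has a component without rational curves. The gluing kills the fundamental group. Since rational curves specialize to rational curves, the component still obstructs them on the generic smoothing.

Complex surfaces glued along a curve of arithmetic genus two were studied in [FPR] and smoothed in [FFP]. The surfaces in [FFP] have ruled normalization.

Theorem B is proved independently in §5. Like [Ch], it uses product-quotients, but the obstruction is different. Artin–Schreier quotients of the kind used in B(1) go back to Katsura–Ueno [KU]. The obstruction in B(2) is inspired by Campana's non-classical multiple fibres [Ca] and Abramovich's firmaments [Ab]. Lemma 5.1 adapts an argument of Armstrong [Ar].

## 2. Two singular surfaces

Fix a prime $p$. Let $\Lambda$ be the strict henselization of $\mathbb Z_{(p)}$, and fix an embedding $\Lambda\subset\mathbb C$. Choose coprime integers $m,n>1$ prime to $p$. Put $N=mn$ and $G=\mu_n(\Lambda)\times\mu_m(\Lambda)$.

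Let $C/\Lambda$ be the smooth projective curve with affine equation $\eta^m=\xi^n+1$, with its natural $G$-action. It has a single section $\infty$ at infinity, which $G$ fixes. The quotient $C/G$ is $\mathbb P^1$, with three branch points of indices $n,m,N$.

Let $(E,o)$ be an elliptic curve over $\Lambda$. Choose a cyclic isogeny $A\to E$ of degree $N$ and identify its kernel with $G$. The diagonal action on $A\times C$ is free, so
$$S=(A\times C)/G$$
is smooth and projective over $\Lambda$. The projection $f:S\to E$ has the section $\Sigma=(A\times\infty)/G$. We identify the fibre $F=f^{-1}(o)$ with $C$ by $c\mapsto[0,c]$.

We treat two cases together.

- **Case I.** Here $p\geq5$, $(m,n)=(2,3)$ and $(E,o)=(C,\infty)$, so $S$ is bielliptic. Put $W=S$, $D_1=\Sigma$ and $D_2=F$.
- **Case II.** Here $p,m,n,E$ are arbitrary. Put $W=S\sqcup\mathbb P^2$ and $D_1=\Sigma$. Let $D_2\subset\mathbb P^2$ be $E$ embedded by $|3o|$.

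Both $D_i$ are identified with $E$. In Case I their intersection corresponds to $o$ on each. So there is a finite morphism $D=D_1\cup D_2\to E$.

Let $\mathcal Z=W\sqcup_DE$ be the pushout [Fe, Théorème 5.4], and let $\nu:W\to\mathcal Z$ be the resulting finite map. Taking the difference of the restrictions to $D_1$ and $D_2$ gives an exact sequence
$$0\to\mathcal O_{\mathcal Z}\to\nu_*\mathcal O_W\to J\to0,\tag{1}$$
where $J=\mathcal O_E(-o)$ in Case I and $J=\mathcal O_E$ in Case II. Thus the proper $\Lambda$-scheme $\mathcal Z$ is flat, and its formation commutes with base change.

Let $k_0$ be $\overline{\mathbb F}_p$ or $\mathbb C$, and put $Z=\mathcal Z\otimes_\Lambda k_0$. We keep the other letters for the base changes.

### Local structure

The surface $Z$ is smooth outside $E$. It has normal crossings along $E$, except at $o$ in Case I.

For that point, let $z$ be a parameter of $E$ at $o$. Pulling $z$ back through $f$ and through the projection to $C=E$ gives étale-local coordinates $x,y$ on $S$. In them $\Sigma=\{y=0\}$ and $F=\{x=0\}$, and
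$$\widehat{\mathcal O}_{Z,o}=\{g\in k_0[[x,y]]:g(z,0)=g(0,z)\}.$$
Put
$$u=x+y,\qquad v=xy,\qquad w=x^2y.$$
The ring $k_0[[x,y]]$ is free over $k_0[[u,v]]$ with basis $1,x$. Hence $\widehat{\mathcal O}_{Z,o}=k_0[[u]]+v\,k_0[[x,y]]$ is free with basis $1,w$. Since $uv-w=xy^2$, the germ $(Z,o)$ is the hypersurface
$$P(u,v,w):=w(uv-w)-v^3=0.\tag{2}$$
The polynomial $P$ is homogeneous of degree $6$ for the weights $(1,2,3)$.

In both cases $Z$ is therefore a reduced local complete intersection, and $\omega_Z$ is invertible. We have $\nu^*\omega_Z\cong\omega_W(D)$, because this holds over the normal crossing locus and $W$ is smooth.

**Lemma 2.1.**

1. *$h^0(\mathcal O_Z)=1$ and $h^1(\mathcal O_Z)=h^2(\mathcal O_Z)=0$.*
2. *In Case I, $\omega_Z$ is ample and $\omega_Z^2=2$. In Case II, $\omega_Z$ is nef and not numerically trivial, and $\omega_Z^2=0$.*
3. *$\mathcal Z$ is projective over $\Lambda$.*
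4. *In Case I, $Z$ has no rational curve. In Case II, every rational curve lies in $\mathbb P^2$, where $\omega_Z$ is trivial.*

*Proof.* (1) The group $G$ acts trivially on $H^*(\mathcal O_A)$, and $H^1(\mathcal O_C)^G=0$. By Künneth, $f^*:H^i(\mathcal O_E)\to H^i(\mathcal O_S)$ is an isomorphism for all $i$.

For $c\in H^1(\mathcal O_E)$, the class $f^*c$ restricts to $c$ on $D_1$ and to $0$ on $D_2$. So $H^1(\mathcal O_W)\to H^1(J)$ is a nonzero map between one-dimensional spaces. The map $H^0(\mathcal O_W)\to H^0(J)$ is surjective with one-dimensional kernel. The claim follows from sequence (1).

(2) In Case I, $K_S$ is torsion, $D^2=2$, and $D$ pulls back to the ample divisor $A\times\infty+G\times C$. In Case II, $K_S+\Sigma$ pulls back to $\mathrm{pr}_C^*(K_C+\infty)$, and $K_{\mathbb P^2}+D_2\sim0$.

(3) In Case I use $\omega_{\mathcal Z/\Lambda}$. In Case II, the normal bundle of $\Sigma$ comes from a character of $G$, so its $N$-th power is trivial. The ample bundles $\mathcal O_S(3F+N\Sigma)$ and $\mathcal O_{\mathbb P^2}(1)$ both restrict to $\mathcal O_E(3o)$, and so they glue.

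(4) A map $\mathbb P^1\to S$ lifts to the étale cover $A\times C$, so it is constant. Every irreducible curve in $Z$ other than $E$ is the birational image of a curve in $W$. ∎

**Lemma 2.2.** *For $k_0=\mathbb C$, the space $Z(\mathbb C)$ is simply connected.*

*Proof.* The map $f$ is a fibre bundle with a section, so $\pi_1(S)=\pi_1(F)\rtimes\pi_1(\Sigma)$.

*Case I.* By van Kampen's theorem, $\pi_1(Z)$ is the quotient of $\pi_1(S)$ that identifies corresponding elements of $\pi_1(F)$ and $\pi_1(\Sigma)$. These two subgroups generate $\pi_1(S)$ and have the same image. So $\pi_1(Z)$ is a quotient of $\pi_1(F)=\mathbb Z[\zeta_6]$, and in particular is abelian. Conjugation by a suitable element of $\pi_1(\Sigma)$ acts on $\pi_1(F)$ as $\zeta_6$. Hence $\pi_1(Z)$ is a quotient of $\mathbb Z[\zeta_6]/(1-\zeta_6)=0$.

*Case II.* Now $\pi_1(Z)$ is the quotient of $\pi_1(S)$ by the normal closure of $\pi_1(\Sigma)$. The group $\pi_1(S)/\pi_1(A)$ is the orbifold fundamental group of $[C/G]$, namely
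$$\langle\gamma_0,\gamma_1,\gamma_\infty\mid\gamma_0^n,\ \gamma_1^m,\ \gamma_\infty^N,\ \gamma_0\gamma_1\gamma_\infty\rangle .$$
The subgroup $\pi_1(\Sigma)$ contains $\pi_1(A)$ and maps onto $\langle\gamma_\infty\rangle$. Thus $\pi_1(Z)=\langle\gamma_0\mid\gamma_0^n,\gamma_0^m\rangle=1$. ∎

## 3. Vanishing of the obstructions

Let $\tau$ and $\overline\Omega$ be the kernel and the image of $\Omega_Z\to\nu_*\Omega_W$.

**Lemma 3.1.** $H^0(Z,\overline\Omega\otimes\omega_Z)=0$.

*Proof.* This space is contained in $H^0(W,\Omega_W(K_W+D))$.

*Case II.* The plane contributes $H^0(\Omega_{\mathbb P^2})=0$. The surface $S$ contributes
$$H^0(C,K_C+\infty)^G\oplus H^0(C,2K_C+\infty)^G.$$
By the residue theorem, the first summand is $H^0(K_C)^G=0$.

An element of the second summand descends to a rational quadratic differential $\theta$ on $\mathbb P^1$. At a point of ramification index $e$, its pullback has order $e(\operatorname{ord}\theta+2)-2\geq-1$. So $\theta$ has at most simple poles at the three branch points and no other poles. Since $\deg2K_{\mathbb P^1}=-4$, we get $\theta=0$.

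*Case I.* Let $\alpha,\beta$ be nonzero regular $1$-forms on $A,C$. Since $h^0(\mathcal O_C(\infty))=1$, a section of $\Omega_S(K_S+D)$ pulls back to
$$(\varphi\alpha+\psi\beta)\otimes(\alpha\wedge\beta),$$
where $\varphi,\psi$ are rational functions on $A$ with at most simple poles along $G$ and no other poles.

The group $G$ fixes $\alpha$ and acts on $\beta$ by a character $\chi$ of order $6$. So $\varphi$ and $\psi$ are eigenfunctions for the nontrivial characters $\chi^{-1}$ and $\chi^{-2}$. If either is regular at $0\in A$, it is regular everywhere, hence constant, hence zero.

A generator of $\omega_Z$ at $o$ pulls back to a unit times $\alpha\wedge\beta/xy$. With respect to this generator, our section is a $1$-form
$$y(c_1\,dx+c_2\,dy)+\text{higher order terms},$$
where $c_1,c_2$ are nonzero multiples of the polar coefficients of $\varphi,\psi$ at $0$.

Suppose this form lies in $\overline\Omega$. The completion of $\overline\Omega$ at $o$ is generated by $du,dv,dw$ over $\widehat{\mathcal O}_{Z,o}$. Give $x,y,dx,dy$ degree $1$. Then the degree $2$ part of this module is spanned by
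$$u\,du=(x+y)(dx+dy),\qquad dv=y\,dx+x\,dy.$$
A linear combination of these with no $x\,dx$ term and no $x\,dy$ term is zero. So $c_1=c_2=0$, and therefore $\varphi=\psi=0$. ∎

Put $\mathcal T^1=\mathcal Ext^1(\Omega_Z,\mathcal O_Z)$ and $M=\mathcal Ext^1(\tau,\mathcal O_Z)$.

**Proposition 3.2.**

1. *The map $\mathcal T^1\to M$ is surjective, and it is an isomorphism on the normal crossing locus.*
2. *$M$ is a line bundle on $E$, of degree $4$ in Case I and $9$ in Case II.*
3. *$\operatorname{Ext}^2(\Omega_Z,\mathcal O_Z)=0$, and $\operatorname{Ext}^1(\Omega_Z,\mathcal O_Z)\to H^0(E,M)$ is surjective.*

*Proof.* (1) Locally $\Omega_Z$ has a free resolution of length one. So it has no nonzero subsheaf with finite support, and neither does $\tau$. Thus $\tau$ is a one-dimensional Cohen–Macaulay sheaf with support $E$. By local duality on the Gorenstein surface $Z$, the same is true of $M$, and $\mathcal Ext^i(\tau,\mathcal O_Z)=0$ for $i\neq1$.

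The sheaf $\overline\Omega$ is torsion free, so $\mathcal Ext^2(\overline\Omega,\mathcal O_Z)=0$. Hence $\mathcal T^1\to M$ is surjective.

On the normal crossing locus there is a canonical isomorphism [Fr]
$$\mathcal T^1\cong N_{D_1/W}\otimes N_{D_2/W}.\tag{3}$$
For a local equation $ab=0$, it sends the class of the deformation $ab=\varepsilon$ to $\partial_a\otimes\partial_b$. A quotient of a line bundle on an integral curve that has full support equals the line bundle. This proves (1).

(2) The sheaf $M$ has no subsheaf with finite support and is generically a line bundle on $E$. So it is killed by the ideal of $E$, and it is a line bundle on $E$. In Case II, (3) gives degree $0+9$.

In Case I, the class $e$ of the deformation $P=\varepsilon$ generates $\mathcal T^1$ near $o$, and hence generates $M$ there. Along $E=\{v=w=0\}$, where $u=z\neq0$, we can factor $P=ab$ étale locally, with
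$$a\equiv w,\qquad b\equiv uv-w\pmod{(v,w)^2}.$$
Recall that $w=x^2y$ and $uv-w=xy^2$. So the conormal class of $a$ along $\Sigma$ is $z^2y$, and that of $b$ along $F$ is $z^2x$. Under (3),
$$e=z^{-4}\,\partial_y\otimes\partial_x .$$
Hence $M\cong N_{\Sigma/S}\otimes N_{F/S}\otimes\mathcal O_E(4o)$, which has degree $4$.

(3) We have $\operatorname{Ext}^i(\tau,\mathcal O_Z)=H^{i-1}(M)$. This gives an exact sequence
$$\operatorname{Ext}^1(\Omega_Z,\mathcal O_Z)\to H^0(M)\to\operatorname{Ext}^2(\overline\Omega,\mathcal O_Z)\to\operatorname{Ext}^2(\Omega_Z,\mathcal O_Z)\to H^1(M).$$
The middle term vanishes by Serre duality and Lemma 3.1. The last term vanishes by (2). ∎

## 4. Proof of Theorem A

### Step 1. A smooth base in mixed characteristic

Embed $\mathcal Z\subset\mathbb P^r_\Lambda$ so that $H^1(\mathcal O_Z(1))=0$ on both fibres. The Euler sequence and $H^2(\mathcal O_Z)=0$ give $H^1(T_{\mathbb P^r}|_Z)=0$. The conormal sequence gives
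$$H^0(N_Z)\to\operatorname{Ext}^1(\Omega_Z,\mathcal O_Z)\to H^1(T_{\mathbb P^r}|_Z)\to H^1(N_Z)\to\operatorname{Ext}^2(\Omega_Z,\mathcal O_Z).$$
By Proposition 3.2, $H^1(N_Z)=0$ and $H^0(N_Z)\to H^0(M)$ is surjective. Since $Z$ is a local complete intersection, the Hilbert scheme is smooth over $\Lambda$ at $[Z]$, with relative tangent space $H^0(N_Z)$ [Ko, I.2].

Consider the open subset of the Hilbert scheme where it is smooth over $\Lambda$ and where the fibres are local complete intersections satisfying Lemma 2.1(1). Let $\mathcal H$ be its connected component containing the section $[\mathcal Z]$, and let $h_0$ be the closed point of this section.

The scheme $\mathcal H$ is integral. Its generic fibre is smooth and has a rational point, so $\mathcal H_{\mathbb C}$ is irreducible. Let $\mathcal U\subset\mathcal H$ be the open set parametrizing smooth surfaces.

### Step 2. Smoothings over $k_0$

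The bundle $M$ is very ample. By Bertini's theorem it has a section $s$ with only simple zeros and with $s(o)\neq0$.

Choose a smooth pointed curve $(T,0)\to(\mathcal H_{k_0},[Z])$ whose tangent vector maps to $s$. Let $t$ be a corresponding parameter at $0$, and let $\mathcal X\to T$ be the induced family.

We claim that near each point of $Z$ the family has one of the following forms. This holds formally, and also analytically when $k_0=\mathbb C$.

| Type | Point of $Z$ | Local model |
|---|---|---|
| (a) | smooth point | $t$ is a coordinate on a smooth threefold |
| (b) | normal crossing, $s\neq0$ | $ab=t$, with a further coordinate $z$ |
| (c) | normal crossing, $s=0$ | $ab=tz$ |
| (d) | $o$, in Case I | $P(u,v,w)=t$ |

At a normal crossing point, the versal deformation of a node gives an equation $ab=t\,h(z,t)$, in any characteristic. Here $h(z,0)$ represents $s$. So $h$ is either a unit or a possible choice of the coordinate $z$. This gives (b) and (c).

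At $o$ in Case I, the equation is $P=th$, where $h$ is a unit because $s(o)\ne0$. Solving for $t$ gives $t=\delta^6P$ for a unit $\delta(u,v,w)$, since $6$ is invertible. Replacing $(u,v,w)$ by $(\delta u,\delta^2v,\delta^3w)$ gives (d).

Each model is smooth over $t\ne0$. For (d) this follows from Euler's identity, again because $6$ is invertible. By properness, $\mathcal X\to T$ is smooth over a punctured neighbourhood of $0$. So the generic point of $T$ maps to $\mathcal U$.

### Step 3. The complex smoothing is simply connected

Take $k_0=\mathbb C$ and a small $\epsilon>0$. Let $\mathcal X_+$ and $\mathcal X_{\geq0}$ be the parts of $\mathcal X$ over the real intervals $(0,\epsilon)$ and $[0,\epsilon)$. By Ehresmann's theorem, $\mathcal X_+\cong X_t\times(0,\epsilon)$.

Each local model is homogeneous for positive weights. So each point of $Z$ has a basis of neighbourhoods $V$, namely weighted balls, such that $V\cap\mathcal X_+$ is homotopy equivalent to the affine fibre $\{t=1\}$ of the model. In types (a) to (d), these fibres are
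$$\mathbb C^2,\qquad\mathbb C^*\times\mathbb C,\qquad\mathbb C^2,\qquad\Phi=\{uvw=1+w^2+v^3\}.$$
All four are connected.

The smooth irreducible surface $\Phi$ is also simply connected. Its open subset $\{vw\neq0\}$ is $(\mathbb C^*)^2$ with coordinates $v,w$, and the fundamental group of this subset surjects onto $\pi_1(\Phi)$. The two generators are meridians of the curves $\{v=0,\ w=i\}$ and $\{w=0,\ v=-1\}$, so they are trivial in $\Phi$.

At a point of type (b), the group $\pi_1(V\cap\mathcal X_+)$ is generated by a small loop $(a,b)=(\varrho e^{i\theta},\varrho e^{-i\theta})$ with $z$ constant. Up to inversion, the free homotopy class of this loop in $\mathcal X_+$ is locally constant as the point moves.

The points of type (b) form a connected set, namely $E$ minus finitely many points. There is a point of type (c), because $\deg M>0$. Near it, the loop lies in a contractible subset of $\mathcal X_+$. Hence all these loops are null-homotopic in $\mathcal X_+$.

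Let $\mathcal P$ be the sheaf of sections of the universal cover of $\mathcal X_+$, and let $j:\mathcal X_+\to\mathcal X_{\geq0}$ be the inclusion. We have shown that each $V\cap\mathcal X_+$ is nonempty and connected and that $\mathcal P$ is constant on it. So $j_*\mathcal P$ is locally constant with nonempty stalks.

By Lemma 2.2, $j_*\mathcal P$ has a section over $Z$. This section extends to a neighbourhood of the compact set $Z$, and that neighbourhood contains $X_t$ for small $t>0$. The universal cover of $X_t$ therefore has a section, so $\pi_1(X_t)=1$.

### Step 4. All smooth fibres

Since $\mathcal U(\mathbb C)$ is connected, all complex fibres over $\mathcal U$ are topologically simply connected.

Grothendieck's specialization theorem [SGA1, X, 2.4 and 3.9] applies to a smooth proper family with geometrically connected fibres. It says that the specialization map on geometric étale fundamental groups is surjective, and is bijective when the special point has characteristic zero.

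Specializing to a complex point shows that the geometric generic fibre over $\mathcal U$ is simply connected. Hence every geometric fibre over $\mathcal U$ is simply connected.

All these fibres have $p_g=q=0$. They have $K^2=2$ in Case I and $K^2=0$ in Case II. Noether's formula gives $b_2=10-K^2$.

The geometric generic fibre has characteristic zero and $p_g=0$, so it has $\rho=b_2$ by the Lefschetz $(1,1)$-theorem. The Picard number cannot drop under specialization. So every geometric fibre is supersingular.

Finally, $\mathcal U$ is smooth over $\Lambda$, so its geometric fibres in characteristic $p$ lift to the Witt vectors.

### Step 5. Choice of the surface

We choose a discrete valuation ring $R\subset k$ with residue field $\overline{\mathbb F}_p$, and a map $\operatorname{Spec}R\to\mathcal H$ that sends the closed point to $h_0$ and the generic point into $\mathcal U$.

If $\operatorname{char}k=p$, take $R=\mathcal O_{T,0}$ from Step 2 with $k_0=\overline{\mathbb F}_p$. It embeds in $k$ because $k\neq\overline{\mathbb F}_p$.

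If $\operatorname{char}k=0$, take $p=5$ and $R=\Lambda$, which embeds in $\overline{\mathbb Q}\subset k$. Choose étale coordinates centred at $h_0$. By Hensel's lemma, they identify the $\Lambda$-points through $h_0$ with $(p\Lambda)^d$. This set is Zariski dense in affine space over the fraction field, so one of these points maps generically into $\mathcal U$.

Let $X$ be the resulting surface over $k$. By Lemma 2.1(2), $K_X$ is ample in Case I. In Case II, $K_X$ is nef and not numerically trivial, and $K_X^2=0$. So $X$ is then minimal with $\kappa=1$. It has an elliptic or quasi-elliptic fibration whose fibre is numerically a positive multiple of $K_X$ [BM].

### Step 6. Rational curves

We may assume that $k$ is the algebraic closure of $\operatorname{Frac}R$. Indeed, if a surface over an algebraically closed field has finitely many rational curves, spreading out shows that it acquires no new ones over a larger field. Fix a valuation ring $\overline R$ of $k$ dominating $R$.

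A nonconstant map $g:\mathbb P^1\to X$ is defined over a finite extension $L$ of $\operatorname{Frac}R$. Put $R'=\overline R\cap L$, a discrete valuation ring. After blowing up closed points of $\mathbb P^1_{R'}$, the map $g$ extends to the family over $R'$. The special fibre of the source is a connected union of projective lines, and it maps to $Z$.

*Case I.* By Lemma 2.1(4), all these lines are contracted. So $g^*\mathcal O(1)$ has degree zero, a contradiction. Hence $X$ has no rational curve.

*Case II.* The image of the special fibre is a connected curve, and by Lemma 2.1(4) it lies in $\mathbb P^2$. So $\deg g^*K_X=0$, and every rational curve of $X$ lies in a fibre of the fibration.

It also follows that a point of $X$ specializing into $S\setminus\Sigma$ lies on no rational curve. Such points exist by Hensel's lemma over $\overline R$. On a quasi-elliptic surface every point lies on a rational curve, so the fibration is elliptic. All rational curves are therefore components of its finitely many singular fibres.

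This proves Theorem A. ∎

## 5. Proof of Theorem B

Let $k$ be algebraically closed of characteristic $p$. The notation of this section is independent of the previous ones.

Let a finite group $G$ act faithfully on smooth projective curves $C_1,C_2$, with $B=C_1/G\cong\mathbb P^1$. Its order may be divisible by $p$. Let $X$ be a resolution of $(C_1\times C_2)/G$. The general fibre of $X\to B$ is $C_2$. Call an element or subgroup of $G$ *admissible* if it fixes a point of $C_2$.

### 5.1. Three lemmas

**Lemma 5.1.** *Assume the following.*

1. *Some point of $C_1$ has stabilizer $I$ with $C_2/I\cong\mathbb P^1$.*
2. *The stabilizers of points of $C_1$ are generated by admissible elements, except possibly over two points of $B$. Over those two points their orders are prime to $p$ and to each other.*

*Then $X$ is simply connected.*

*Proof.* Let $\widetilde C_i$ be the universal pro-étale cover of $C_i$. Put $\Pi_i=\pi_1^{\text{ét}}(C_i)$, and let $\Gamma_i$ be the Galois group of $\widetilde C_i\to C_i/G$. The stabilizer in $\Gamma_i$ of a point of $\widetilde C_i$ maps isomorphically onto the stabilizer in $G$ of its image.

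By [SGA1, X, 1.7], $\widetilde C_1\times\widetilde C_2$ is the universal cover of $C_1\times C_2$. Its function field is Galois over $k(X)$ with group $\Gamma=\Gamma_1\times_G\Gamma_2$.

Let $X'\to X$ be a connected Galois étale cover with group $Q$. The map $C_1\times C_2\dashrightarrow X$ is defined outside finitely many points. By purity, the pullback of $X'$ extends to an étale cover of $C_1\times C_2$. So $Q$ is a quotient of $\Gamma$.

We claim that any $\gamma\in\Gamma$ fixing a point $(\tilde c_1,\tilde c_2)$ is trivial in $Q$. Such a $\gamma$ preserves the rank two valuation defined by the flag $(\tilde c_1,\tilde c_2)\in\widetilde C_1\times\{\tilde c_2\}$. This valuation has residue field $k$, so its centre on $X'$ is a closed point, which $\gamma$ fixes. Since $Q$ acts freely on $X'$, the claim follows.

By (1), there is a homomorphic section $s:I\to\Gamma_1$ whose image fixes a point. Let $\Gamma_2^I$ be the preimage of $I$ in $\Gamma_2$. It is the Galois group of $\widetilde C_2$ over $C_2/I\cong\mathbb P^1$, so it is topologically generated by point stabilizers. The homomorphism
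$$\Gamma_2^I\to\Gamma,\qquad\gamma\mapsto(s(\bar\gamma),\gamma)$$
sends these generators to elements with fixed points. So its image, which contains $1\times\Pi_2$, is trivial in $Q$.

Thus $Q$ is a quotient of $\Gamma_1$ and defines a Galois cover $B'\to B$. If $\gamma_1\in\Gamma_1$ has a fixed point and admissible image in $G$, it extends to an element $(\gamma_1,\gamma_2)\in\Gamma$ with a fixed point. So $\gamma_1$ is trivial in $Q$.

By (2), $B'\to B$ is therefore unramified outside two points, where it has coprime tame indices $e_1,e_2$. Riemann–Hurwitz gives $|Q|/e_1+|Q|/e_2\leq2$. Hence $e_1=e_2=|Q|$, and $Q=1$. ∎

The next lemma also controls curves that are inseparable over $B$.

**Lemma 5.2.** *Let $R$ be the normalization of an irreducible curve in $X$ that dominates $B$. There is a separable cover $R_s\to B$ with $g(R_s)=g(R)$ and with the following property. Each ramification index over a point $b\in B$ is divisible by $[G_c:H]$, for some $c\in C_1$ over $b$ and some admissible subgroup $H$ of its stabilizer $G_c$.*

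*Proof.* Let $\widetilde R$ be the normalization of an irreducible curve in $C_1\times C_2$ lying over $R$, and let $G'\subset G$ be its stabilizer. Since $G$ acts freely over a dense open subset of $B$, we have $R=\widetilde R/G'$.

Let $\widetilde R_s$ be the curve whose function field is the separable closure of $k(B)$ in $k(\widetilde R)$. This field is $G'$-stable and contains $k(C_1)$. Put $R_s=\widetilde R_s/G'$. The maps $\widetilde R\to\widetilde R_s$ and $R\to R_s$ are purely inseparable, so they are bijective and preserve the genus.

Let $\tilde r\in\widetilde R_s$ lie over $r\in R_s$, $c\in C_1$ and $b\in B$. Its stabilizer $H\subset G'$ fixes the corresponding point of $\widetilde R$, and hence a point of $C_1\times C_2$. So $H$ is an admissible subgroup of $G_c$. Computing the ramification index $e(\tilde r/b)$ in two ways gives
$$|H|\,e(r/b)=e(\tilde r/c)\,|G_c| .\qquad∎$$

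**Lemma 5.3** (Shioda [Sh74]). *A smooth projective surface rationally dominated by a supersingular surface is supersingular.*

*Proof.* Blowing up preserves $b_2-\rho$. Push-forward along a generically finite morphism is surjective on $H^2(-,\mathbb Q_\ell(1))$ and preserves divisor classes. ∎

### 5.2. Proof of Theorem B(1)

**Construction.** Choose coprime integers $m,n>1$ prime to $p$. Choose $\lambda\in k\setminus\mathbb F_p$, and put $\mu=\lambda^p-\lambda\neq0$. Choose $a_1,a_2\in k$ such that $a_1,\ \mu-a_1,\ a_2,\ \mu-a_2$ are distinct. Define $C_1\to\mathbb P^1_u$ by
$$y^p-y=u,\qquad w_1^m=\frac{u-a_1}{u-\mu+a_1},\qquad w_2^n=\frac{u-a_2}{u-\mu+a_2}.$$
These three cyclic extensions have pairwise coprime degrees. So the Galois group $G_0$ is cyclic of order $pmn$.

The involution
$$\iota:(u,y,w_1,w_2)\mapsto(\mu-u,\ \lambda-y,\ w_1^{-1},\ w_2^{-1})$$
preserves the equations and acts on $G_0$ by inversion. Put $G=G_0\rtimes\langle\iota\rangle$. Then $B=\mathbb P^1_u/\iota\cong\mathbb P^1$.

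Let $b_1,b_2,b_\infty\in B$ be the images of $u=a_1,a_2,\infty$. The stabilizers on $C_1$ are as follows.

- Over $b_1$ and $b_2$, they are the subgroups of $G_0$ of orders $m$ and $n$.
- Over $b_\infty$, they are conjugate to $I=\mathbb Z/p\rtimes\langle\iota\rangle$, the stabilizer of the point $y=\infty$, $w_1=w_2=1$.
- Every other stabilizer is trivial or generated by an element of $G\setminus G_0$.

Let $C_2$ be an ordinary elliptic curve. Let $G_0$ act on it by translations, through a point of order $pmn$, and let $\iota$ act as $-1$. Every element of $G\setminus G_0$ is admissible, and no nontrivial element of $G_0$ is.

**Fundamental group.** The group $I$ is generated by elements outside $G_0$, and $C_2/I\cong\mathbb P^1$. By Lemma 5.1, $X$ is simply connected.

**Rational curves.** Let $R$ be as in Lemma 5.2, and put $d=\deg(R_s\to B)$. An admissible subgroup meets $G_0$ trivially. So all ramification indices of $R_s$ over $b_1,b_2,b_\infty$ are divisible by $m,n,p$ respectively.

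At a wildly ramified point, the different exponent is at least the ramification index. Riemann–Hurwitz gives
$$2g(R)-2\ \geq\ d\Big(-2+\big(1-\tfrac1m\big)+\big(1-\tfrac1n\big)+1\Big)=d\Big(1-\frac1m-\frac1n\Big)>0.$$
Hence all rational curves lie in the finitely many singular fibres of $X\to B$.

**Supersingularity.** The surface $Y=(C_1\times C_2)/G_0$ is smooth. The group $G_0$ acts trivially on $H^1(C_2,\mathbb Q_\ell)$ and has no invariants in $H^1(C_1,\mathbb Q_\ell)$. So $b_2(Y)=2$, and $H^2(Y)$ is spanned by the two fibre classes. By Lemma 5.3, $X$ is supersingular.

**Vanishing of $p_g$ and $q$.** A regular $2$-form on $X$ pulls back injectively to an invariant form $\theta\wedge\beta$. Here $\beta$ is a fixed nonzero translation-invariant form on $C_2$, and $\theta$ is regular on $C_1$. Thus $\theta$ is $G_0$-invariant and comes from a rational form $\theta_0$ on $\mathbb P^1_u$.

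The cover is tame over $\mathbb A^1_u$, so $\theta_0$ is regular there. At infinity the ramification index is $p$, and the different exponent is $2p-2$ because $du=-dy$. Hence
$$p\operatorname{ord}_\infty\theta_0+2p-2\geq0,$$
so $\theta_0$ has at most a simple pole. Since $\deg K_{\mathbb P^1}=-2$, we get $\theta_0=0$. Thus $p_g(X)=0$.

Since $H^2(\mathcal O_X)=0$, the Picard scheme is smooth. It has dimension zero because $X$ is simply connected. So $q=0$.

**Kodaira dimension.** Replace $X$ by its relatively minimal model over $B$. This preserves the properties already proved. The fibres over $b_1,b_2$ are multiple, with multiplicities $m,n$ prime to $p$, so they are tame. Since $\chi(\mathcal O_X)=1$, the canonical bundle formula [BM] gives
$$K_X\equiv c\cdot(\text{fibre}),\qquad c\geq-1+\big(1-\tfrac1m\big)+\big(1-\tfrac1n\big)>0.$$
So $X$ is minimal, with $\kappa(X)=1$ and $K_X^2=0$. Noether's formula gives $b_2=10$. ∎

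### 5.3. Proof of Theorem B(2)

Take $(a,b)=(2,(p^2+1)/2)$ if $p$ is odd, and $(a,b)=(3,11)$ if $p=2$. Then $a$ and $b$ are coprime, and $N=ab\geq10$ equals $p^r+1$ for some $r$. Consider the smooth projective curves
$$C_1:\ x^N+y^N=1,\qquad C_2:\ v^b=1-u^N.$$
Let $(\zeta,\zeta')\in G=\mu_a\times\mu_b$ act by
$$(x,y)\mapsto(x,\zeta\zeta'y),\qquad(u,v)\mapsto(\zeta u,\zeta'v).$$
Both quotients are $\mathbb P^1$. On $C_1$, the group $G$ fixes $N$ points and acts freely elsewhere. On $C_2$, the stabilizers are $\mu_a$ over $u=0,\infty$ and $\mu_b$ over $u^N=1$, and they are trivial elsewhere. So $G$ is generated by admissible elements, and $X$ is simply connected by Lemma 5.1.

The group $G$ itself is not admissible. So in Lemma 5.2, all ramification indices over the $N$ branch points are at least $2$, and
$$2g(R)-2\geq d\,(N/2-2)>0,\qquad d=\deg(R_s\to B).$$
The general fibre $C_2$ has genus $(b-1)(N-2)/2\geq2$. Hence $X$ contains only finitely many curves of geometric genus at most $1$.

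The curve $C_1$ is the Fermat curve of degree $p^r+1$. Its Jacobian is isogenous to a power of a supersingular elliptic curve [SK]. The same holds for $C_2$, which $C_1$ dominates through $(u,v)=(x,y^a)$. Thus
$$\rho(C_1\times C_2)=2+4g(C_1)g(C_2)=b_2(C_1\times C_2).$$
By Lemma 5.3, $X$ is supersingular.

Suppose that $X$ is not of general type. By the classification of surfaces [BM], its minimal model is then rational, Enriques, a K3 surface with $\rho=22$, or of Kodaira dimension one. Each of these is covered by curves of arithmetic genus at most $1$. This is a contradiction, so $X$ is of general type. ∎
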